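\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\im}{\mathrm i}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bu}{\mathbf u}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\Rm}{\mathbf R_{\min}}
\newcommand{\err}{\mathfrak e}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

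\begin{document}

\title{Refined profiles and asymptotic stability in the energy space for Klein--Gordon equations with quadratic interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that small finite energy solutions of the quadratic Klein--Gordon equation with a trapping potential scatter, in dimensions two and three, under the usual spectral hypotheses and a Fermi Golden Rule. There may be any number of internal modes, with arbitrary multiplicities and orders of resonance. The quadratic case had been treated in dimension three for one favorably placed mode and for smooth localized data. The same theorem gives the asymptotic stability of relativistic solitons with internal modes in $\R^3$, such as Q-balls, under perturbations without symmetry or decay. The proof combines the refined profile of Cuccagna and Maeda with a quadratic variation norm for the radiation.
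\end{abstract}

\section{Introduction}

This paper is about the Klein--Gordon system
\begin{equation}\label{kg}
\partial_t^2u-\Delta u+M^2u=F(x,u),\qquad u:\R^{1+d}\to\R^K,\quad d\in\{2,3\},
\end{equation}
with $M=\operatorname{diag}(m_1,\dots,m_K)$, $m_a>0$. We take $F(x,u)=f(u)+f_{\rm loc}(x,u)$, where both terms are smooth and are gradients in $u$. We require $f(0)=0$ and $f'(0)=0$, and that the derivatives of $f$ of order at least three be bounded. Thus \emph{$f$ may have a quadratic part}. Every function $\jp x^j\partial_x^\alpha\partial_u^kf_{\rm loc}$ is required to be bounded, on $\R^d\times\R^K$ if $k\ge2$ and on $\R^d\times\{0\}$ if $k\le1$.

With $\bu=(u,\partial_tu)$ and $B=\sqrt{M^2-\Delta}$, the system reads
\[
\partial_t\bu=\bA\bu+\bF(\bu),\qquad \bA=\begin{pmatrix}0&1\\-B^2&0\end{pmatrix},\qquad \bF(\bu)=(0,F(x,u_1)).
\]
It is locally well posed in $\cH=H^1\times L^2$, which we norm by $\|\bu\|_\cH^2=\|Bu_1\|_{L^2}^2+\|u_2\|_{L^2}^2$. The basic example is the scalar equation
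\begin{equation}\label{model}
\partial_t^2u+Hu=f(u)+b(x)u^2,\qquad H=-\Delta+V+m^2,\quad V,b\in\mathcal S(\R^d,\R).
\end{equation}

The eigenvalues of $H$ in $(0,m^2)$, called internal modes, produce periodic solutions of the linear equation. Following Sigal \cite{Si}, Soffer and Weinstein \cite{SW} showed that a cubic nonlinearity makes such a mode radiate and decay. Bambusi and Cuccagna \cite{BC} extended this to many modes and to all small data in $\cH$, for $d=3$ and $f=O(u^3)$. Our purpose is to solve the corresponding problem for quadratic nonlinearities, in dimension two as well as three. We also treat the case where the potential is created by a soliton which is free to move.

We study \eqref{kg} near a state $\bQ$, in one of two settings.
\begin{itemize}
\item[(I)] $d\in\{2,3\}$ and $\bQ$ is a static solution in the Schwartz class, for instance $\bQ=0$ for \eqref{model}. In this setting the symbols $D$, $p$ and $\theta$ below are void.
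\item[(II)] $d=3$, $f_{\rm loc}=0$, and $D=(\partial_{x_1},\partial_{x_2},\partial_{x_3})$ or $D=(\partial_{x_1},\partial_{x_2},\partial_{x_3},J)$. Here $J$ is a real antisymmetric matrix with $JM=MJ$, $e^{2\pi J}=1$ and $f(e^{sJ}u)=e^{sJ}f(u)$. We are given Schwartz functions $\bQ_p$, depending smoothly on $p$ near $p_0=(0,\omega)$, such that $e^{tp\cdot D}\bQ_p$ solves \eqref{kg}. We put $\bQ=\bQ_{p_0}$.
\end{itemize}
The family in (II) is what one obtains by applying Lorentz boosts to a static solution, or to a branch of standing waves $e^{\omega tJ}Q_\omega$. When $J$ is absent we put $J=0$ and $\omega=0$.

The linearized operator at $\bQ$ is
\[
\cL=\cL_0+\cV,\qquad \cL_0=\bA-\omega J,\qquad \cV=\bF'(\bQ).
\]
Diagonalize $M$ and $J$ simultaneously on $\C^K$, and call $\im q_a$ the eigenvalues of $J$. For $g=(g_1,g_2)$ put $\jp\xi_a=(m_a^2+|\xi|^2)^{1/2}$ and $g_a^\pm(\xi)=\widehat g_{1,a}(\xi)\pm\im\jp\xi_a^{-1}\widehat g_{2,a}(\xi)$. Then $\im\cL_0$ multiplies $g_a^\pm$ by $\omega q_a\pm\jp\xi_a$. The numbers $\omega q_a\pm m_a$ are the \emph{thresholds}, and we set $\mu=\min_a(m_a-|\omega q_a|)$.

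\begin{assumption}\label{ass:mass}
If $\partial_a\partial_bf_c(0)\ne0$, then $m_c<m_a+m_b$.
\end{assumption}

\begin{assumption}\label{ass:disc}
We have $\mu>0$, and outside $\{\im\tau:\tau\in\R,\ |\tau|\ge\mu\}$ the spectrum of $\cL$ consists of finitely many eigenvalues. The vectors $D_j\bQ$ and $\partial_{p_j}\bQ_p|_{p_0}$ are a basis of the generalized kernel. The nonzero imaginary eigenvalues are semisimple. We list them with multiplicity as $\pm\im\lambda_j$, $0<\lambda_j<\mu$, $1\le j\le N$, with $\cL\Phi_j=-\im\lambda_j\Phi_j$. None of the numbers
\[
\Lambda_\bn:=\bn\cdot\boldsymbol\lambda,\qquad \bn\in\N_0^N,\quad\boldsymbol\lambda=(\lambda_1,\dots,\lambda_N),
\]
is a threshold.
\end{assumption}

Let $P$ be the Riesz projection of all the eigenvalues in Assumption \ref{ass:disc}, and $P_0$ that of the ones on the imaginary axis. For a fixed $\sigma\ge2$, which may be large, define spaces $E_\pm$ by
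\[
\|g\|_+=\|\jp x^\sigma g\|_{H^1\times L^2},\qquad \|g\|_-=\|\jp x^{-\sigma}g\|_{L^2\times H^{-1}}.
\]

\begin{assumption}\label{ass:lap}
The operators $(\zeta-\cL)^{-1}(1-P):E_+\to E_-$ are uniformly bounded for $\Re\zeta>0$. They extend continuously to each point $\zeta=-\im\tau$ such that $\tau\in\R$ is not a threshold. We denote the boundary value by $R(\tau)$.
\end{assumption}

\begin{remark}\label{rem:model}
Assumption \ref{ass:mass} is automatic when all masses are equal or when $f=O(u^3)$. Assumption \ref{ass:disc} permits unstable eigenvalues and arbitrary integer relations among the $\lambda_j$. Assumption \ref{ass:lap} is the limiting absorption principle, and expresses the absence of eigenvalues and resonances in the essential spectrum.

Consider \eqref{model} with $\bQ=0$ and $H>0$, and let $0$ be neither an eigenvalue nor a resonance of $-\Delta+V$. Then the $\lambda_j^2$ are the eigenvalues of $H$, and Assumption \ref{ass:disc} only says that $\Lambda_\bn\ne m$. Moreover
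\[
(\zeta-\cL)^{-1}g=\big(\zeta R_\zeta g_1+R_\zeta g_2,\ -HR_\zeta g_1+\zeta R_\zeta g_2\big),\qquad R_\zeta=(H+\zeta^2)^{-1}.
\]
So Assumption \ref{ass:lap} follows, for large $\sigma$, from the classical weighted bounds for $\jp\zeta R_\zeta$ and $\nabla R_\zeta$ on the continuous subspace of $H$, see \cite{Ag,JK,JN}.
\end{remark}

The refined profile is built from the following sets of indices. Let $\Rm$ be the set of minimal elements of $\{\bn\in\N_0^N:\Lambda_\bn>\mu\}$ for the componentwise order. For $z\in\C^N$ and $\bm=(\bm_+,\bm_-)\in\N_0^{2N}$, put
\[
z^\bm=z^{\bm_+}\bar z^{\bm_-},\qquad \lambda(\bm)=\Lambda_{\bm_+}-\Lambda_{\bm_-},\qquad \rho(z)=\sum_{\bn\in\Rm}|z^\bn|,
\]
\[
\mathbf M=\{\bm\neq0:\ \Lambda_{\bm_++\bm_-}<\mu\ \text{ or }\ \bm_++\bm_-\in\Rm\}.
\]
We call \emph{resonant} the elements $(\bn,0)$ and $(0,\bn)$ with $\bn\in\Rm$.

\begin{lemma}\label{lem:comb}
The sets $\Rm$ and $\mathbf M$ are finite. If $\bm\in\mathbf M$ is not resonant, then $|\lambda(\bm)|<\mu$. If $\bm\notin\mathbf M\cup\{0\}$ and $|z|\le1$, then $|z^\bm|\le|z|\rho(z)$.
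\end{lemma}

The proof is in Appendix \ref{app}.

\begin{proposition}[Refined Profile]\label{prop:rp}
For $(p,z)$ near $(p_0,0)$ there are a real valued profile
\[
\Phi(p,z)=\bQ_p+\sum_{\bm\in\mathbf M}z^\bm\Phi_\bm(p),\qquad \Phi(p_0,z)=\bQ+2\Re\sum_jz_j\Phi_j+O(|z|^2),
\]
with $\jp x^{2\sigma}\Phi$ smooth into $H^4\times H^3$, and a smooth vector field $X=(X_\theta,X_p,X_z)(p,z)$ with $X(p,0)=(p,0,0)$, which have the following properties. The residual
\begin{equation}\label{residual}
\cR:=\bA\Phi+\bF(\Phi)-X_\theta\cdot D\Phi-\partial_p\Phi\,X_p-d_z\Phi\,X_z
\end{equation}
satisfies
\begin{equation}\label{Rexp}
\Big\|\cR-2\Re\sum_{\bn\in\Rm}z^\bn G_\bn\Big\|_+\lesssim(|p-p_0|+|z|)\rho(z),
\end{equation}
where $G_\bn\in E_+$ and $PG_\bn=0$. For $\bn\in\Rm$,
\begin{equation}\label{zn}
d_z(z^\bn)X_z=-\im\Lambda_\bn z^\bn+\sum_{\bn'}c_{\bn\bn'}z^{\bn'}+O\big((|p-p_0|+|z|)\rho(z)\big),
\end{equation}
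where the $c_{\bn\bn'}$ are constants and the sum is over $\bn'\in\Rm$ with $\Lambda_{\bn'}=\Lambda_\bn$ and $|\bn'|>|\bn|$.
\end{proposition}

The proof, which constructs the $G_\bn$, is in Section \ref{sec:rp}. The free spectral density is the quadratic form
\begin{equation}\label{gamma}
\gamma_\tau(g)=\frac12\sum_{a,\pm}\int_{\R^d}\delta\big(\tau-\omega q_a\mp\jp\xi_a\big)\,|g_a^\pm(\xi)|^2\,d\xi .
\end{equation}
By the trace theorem it is bounded on $E_+$ and norm continuous in $\tau$ away from the thresholds. Put $\widetilde G_\bn=G_\bn+\cV R(\Lambda_\bn)G_\bn$. Our last hypothesis is the Fermi Golden Rule (FGR).

\begin{assumption}\label{ass:fgr}
For small $z$, with $\Lambda$ running over the distinct values of $\Lambda_\bn$ on $\Rm$,
\[
\sum_\Lambda\gamma_\Lambda\Big(\sum_{\bn\in\Rm,\ \Lambda_\bn=\Lambda}z^\bn\widetilde G_\bn\Big)\gtrsim\rho(z)^2 .
\]
\end{assumption}

\begin{remark}\label{rem:fgr}
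In the situation of Remark \ref{rem:model}, let the $\lambda_j$ be rationally independent, and let $\phi_j$ be real eigenfunctions of $H$. Define $\phi_\bn$ and $g_\bn$ by induction on $|\bn|$. We start from $\phi_{\mathbf e_j}=\phi_j$. We let $g_\bn$ be the coefficient of $z^\bn$ in the Taylor expansion of $f(\phi)+b\phi^2$, where $\phi=\sum z^{\bn'}\phi_{\bn'}$. We put $\phi_\bn=(H-\Lambda_\bn^2)^{-1}g_\bn$ when $|\bn|\ge2$ and $\Lambda_\bn<m$.

Then $G_\bn=(1-P)(0,g_\bn)$. Assumption \ref{ass:fgr} says that, for $\bn\in\Rm$, the distorted Fourier transform of $g_\bn$ does not vanish identically on the sphere $|\xi|^2=\Lambda_\bn^2-m^2$. For one mode with $2\lambda_1>m$ and the nonlinearity $u^2$ we have $g_2=\phi_1^2$, and this is the condition in \cite{LP}.
\end{remark}

\begin{proposition}\label{prop:gen}
In the situation of Remark \ref{rem:fgr}, for every $f$, Assumption \ref{ass:fgr} holds for $b$ in an open dense subset of $\mathcal S(\R^d,\R)$.
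\end{proposition}

The proof is in Appendix \ref{app}. We can now state the main result.

\begin{theorem}\label{thm:main}
In setting (I) or (II), let Assumptions \ref{ass:mass}, \ref{ass:disc}, \ref{ass:lap} and \ref{ass:fgr} hold. Then there are $\epsilon_0,C>0$ with the following property. Let $\bu\in C([0,\infty),\cH)$ solve \eqref{kg} with
\begin{equation}\label{near}
\sup_{t\ge0}\ \inf_\theta\|\bu(t)-e^{\theta\cdot D}\bQ\|_\cH\le\epsilon\le\epsilon_0 .
\end{equation}
Then there are $p_+$, $\eta_+\in\cH$ and a $C^1$ function $\theta(t)$ such that $|p_+-p_0|+\|\eta_+\|_\cH\le C\epsilon$, $\dot\theta(t)\to p_+$, and
\[
\lim_{t\to\infty}\big\|\bu(t)-e^{\theta(t)\cdot D}\bQ_{p_+}-e^{t\bA}\eta_+\big\|_\cH=0 .
\]
\end{theorem}

\begin{corollary}\label{cor:pot}
Consider \eqref{model} with $d\in\{2,3\}$ and $H>0$. Suppose that $0$ is neither an eigenvalue nor a resonance of $-\Delta+V$, that $\Lambda_\bn\neq m$ for all $\bn$, and that Assumption \ref{ass:fgr} holds. Then every solution with small data in $H^1\times L^2$ is global and scatters in $H^1\times L^2$ to a free wave.
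\end{corollary}

\begin{proof}
Since $H>0$, the conserved energy is comparable to $\|\bu\|_\cH^2$ near $0$. This gives global existence and \eqref{near} with $\bQ=0$.
\end{proof}

\begin{corollary}\label{cor:sol}
In setting (II), under the assumptions of Theorem \ref{thm:main}, a soliton which is orbitally stable in $\cH$ is asymptotically stable in $\cH$.
\end{corollary}

Indeed, orbital stability gives \eqref{near} for all data near $\bQ$. For criteria see \cite{Sh,GSS}.

\begin{remark}
Setting (II) contains Coleman's Q-balls \cite{Co}, for forces of at most cubic growth. It also contains the Friedberg--Lee--Sirlin model \cite{FLS}, where $u=(\varphi,\chi)\in\R^2\times\R$ has the potential energy density
\[
\tfrac12m_1^2(1+\chi)^2|\varphi|^2+\tfrac18m_3^2\big((1+\chi)^2-1\big)^2 .
\]
This model has quadratic interactions, and Assumption \ref{ass:mass} means $m_3<2m_1$. As in the Schr\"odinger theory, the spectral conditions and the FGR are hypotheses. We do not verify them for a particular Q-ball.
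\end{remark}

\begin{remark}
The closest predecessor of Corollary \ref{cor:pot} is the work of L\'eger and Pusateri \cite{LP}. They treat $f=u^2$ in $\R^3$, with one simple mode such that $2\lambda_1>m$, for smooth localized data. They obtain decay rates, which are not available for general data in $\cH$ and which we do not address. For cubic nonlinearities, rates with many modes are in \cite{LLY}, and a planar problem was studied very recently in \cite{2D}. Quadratic interactions with internal modes in the plane also occur for the abelian Higgs vortex, treated by weighted estimates in \cite{LPPSS}. That system has derivative couplings and is not of the form \eqref{kg}.

As for Corollary \ref{cor:sol}, moving Klein--Gordon solitons in $\R^3$ were treated by Nakanishi and Schlag \cite{NS} and by Chen and Jendrej \cite{CJ}, for the cubic equation, which has no internal modes. Moving solitons with internal modes were treated for the Schr\"odinger equation in \cite{Cu,Ba}, and for kinks on the line in \cite{CLY}.
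\end{remark}

Section \ref{sec:mod} sets up the coordinates, and Section \ref{sec:main} proves Theorem \ref{thm:main}. Section \ref{sec:rp} constructs the refined profile. Section \ref{sec:free} contains the estimates for free waves, and Appendix \ref{app} the two remaining proofs.

Here is the plan of the argument. We write $\bu=e^{\theta\cdot D}(\Phi(p,z)+\eta)$. Because $\Phi$ solves the equation up to $O(\rho)$, the radiation $v=e^{\theta\cdot D}\eta$ satisfies
\begin{equation}\label{lab}
\partial_tv=\bA v+\mathbf f(v)+e^{\theta\cdot D}h,\qquad \mathbf f(v)=(0,f(v_1)),
\end{equation}
where $h$ is localized in space and should be square integrable in time. Strichartz estimates alone cannot control the quadratic part of $\mathbf f$. However, a source like $h$ produces a wave for which $e^{-t\bA}v$ has finite quadratic variation, and this is enough to exploit the absence of three wave resonances. By duality, the wave produced by $\mathbf f(v)$ is square integrable in time near the soliton. Thus the quadratic term is handled with the free flow alone, and the potential enters only through Assumption \ref{ass:lap}.

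It remains to show that $\rho\in L^2_t$. We prove that $h\approx2\Re\sum z^\bn\widetilde G_\bn$. By Assumption \ref{ass:fgr}, this source emits a wave whose norm is at least a constant times $\|\rho\|_{L^2}$. By \eqref{near} that wave must be small.

The main idea is the refined profile, introduced by Cuccagna and Maeda \cite{CM1} for small solutions of the Schr\"odinger equation, and adapted by them to solitons and kinks in \cite{CM2,CM3}. It suits the quadratic problem because it changes the radiation only by a localized function of finitely many parameters. So $\mathbf f(v)$ reaches \eqref{lab} unaltered.

Several other ideas are borrowed. Variation spaces are due in this context to Koch and Tataru \cite{KT}, see also \cite{HHK}. Schottdorf \cite{Sc} used them for quadratic Klein--Gordon systems without a potential, and Lemma \ref{lem:tri} is an elementary version of his estimate. Koch and Marzuola \cite{KM} combined them with local smoothing near a KdV soliton. The comparison of moving and static propagators comes from Beceanu \cite{Be}, see also \cite{NS}. Deducing the decay of a source from a bound on the wave that it emits is in the spirit of \cite{KK,KMM}.

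\section{Modulation coordinates and the equation of the radiation}\label{sec:mod}

If $\zeta$ is outside the spectrum of $\cL_0$, then $(\zeta-\cL_0)^{-1}$ is a Fourier multiplier with smooth symbol. It preserves polynomial weights and gains one derivative. Since $\cV g=(0,\partial_uF(x,Q_1)g_1)$ has Schwartz coefficients, the ranges of $P$ and of its adjoint consist of Schwartz functions. In particular $\cV$, $P$ and $PD_j$ are bounded from $E_-$ to $E_+$.

From now on $\bu$ satisfies \eqref{near} with $\epsilon$ small.

\begin{lemma}\label{lem:mod}
There are $C^1$ functions $\theta(t)$, $p(t)$, $z(t)$ such that
\[
\bu=e^{\theta\cdot D}\big(\Phi(p,z)+\eta\big),\qquad P_0\eta=0,\qquad |p-p_0|+|z|+\|\eta\|_\cH\lesssim\epsilon .
\]
\end{lemma}

\begin{proof}
The map $(\theta,p,z,\bu)\mapsto P_0(e^{-\theta\cdot D}\bu-\Phi(p,z))$ is smooth for $\bu\in L^2\times H^{-1}$. By Assumption \ref{ass:disc}, its derivative in $(\theta,p,z)$ at $(0,p_0,0,\bQ)$ is an isomorphism onto the real part of the range of $P_0$. The implicit function theorem gives the coordinates near $\bQ$. The group is $\R^3$ or $\R^3\times S^1$, and the orbit of $\bQ$ is embedded. So the coordinates extend by equivariance to a tube around the orbit, with $\theta$ defined modulo the discrete stabilizer of $\bQ$. We choose a continuous lift of $\theta(t)$ and use $\bu\in C^1(L^2\times H^{-1})$.
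\end{proof}

Set $r=(r_\theta,r_p,r_z)=(\dot\theta,\dot p,\dot z)-X(p,z)$. Substituting into \eqref{kg} and using \eqref{residual}, we get
\begin{equation}\label{eta}
\partial_t\eta=(\bA-\dot\theta\cdot D)\eta+\mathbf f(\eta)+h,\qquad h=\cV\eta+\mathcal N+\cR-\mathcal Mr,
\end{equation}
where
\[
\mathcal N=\bF(\Phi+\eta)-\bF(\Phi)-\cV\eta-\mathbf f(\eta),\qquad \mathcal Mr=r_\theta\cdot D\Phi+\partial_p\Phi\,r_p+d_z\Phi\,r_z .
\]
This is \eqref{lab} for $v=e^{\theta\cdot D}\eta$. To remove the discrete spectrum, we put
\[
\widetilde\cV=\cV-(\cL+1)P,\qquad \widetilde\cL=\cL_0+\widetilde\cV=\cL(1-P)-P .
\]

\begin{lemma}\label{lem:h}
Let $\beta=\epsilon(\rho(z)+\|\eta\|_-)+\|\eta_1\|_{L^4}^2$. Then $|r|\lesssim\beta$ and $|\dot\theta-p_0|\lesssim\epsilon$. Uniformly in $T$,
\begin{equation}\label{hexp}
\Big\|h-\widetilde\cV\eta-2\Re\sum_{\bn\in\Rm}z^\bn G_\bn\Big\|_{L^2(0,T;E_+)}\lesssim\epsilon+\|\beta\|_{L^2(0,T)} .
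\end{equation}
\end{lemma}

\begin{proof}
For $\phi\in\R^K$, the function $y\mapsto f(\phi+y)-f(\phi)-f(y)$ vanishes at $0$ and has derivative $f'(\phi)$ there. Its second derivative is $O(|\phi|)$ everywhere. Together with the bounds on $f_{\rm loc}$, this gives $|\mathcal N|\lesssim\jp x^{-2\sigma}(\epsilon|\eta_1|+|\eta_1|^2)$. The first component of $\mathcal N$ is zero, so $\|\mathcal N\|_+\lesssim\beta$. We also have $|P\mathbf f(\eta)|\lesssim\beta$, and $|P\cR|\lesssim\beta$ by \eqref{Rexp}. Hence \eqref{eta} gives
\begin{equation}\label{Peta}
\partial_tP\eta=\cL P\eta-(\dot\theta-p_0)\cdot PD\eta-P\mathcal Mr+O(\beta).
\end{equation}
Apply $P_0$ to \eqref{Peta}. We have $P_0\eta=0$ and $\dot\theta-p_0=r_\theta+O(\epsilon)$, and $P_0\mathcal M$ is invertible. Therefore $|r|\lesssim\beta+\epsilon|r|$, which proves the first two bounds.

Now \eqref{Peta} reads $\partial_tP\eta=\cL P\eta+O(\beta)$. The vector $P\eta$ lies in the range of $P-P_0$, on which $\cL$ has no imaginary eigenvalue. We integrate the stable part from $0$ and the unstable part from $T$, and obtain $\|P\eta\|_{L^2(0,T)}\lesssim\epsilon+\|\beta\|_{L^2(0,T)}$. With \eqref{Rexp}, this proves \eqref{hexp}.
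\end{proof}

\section{Proof of the main theorem}\label{sec:main}

For a right continuous function $w$ on an interval, with values in a Hilbert space, let
\[
\|w\|_{V^2}^2=\sup_t\|w(t)\|^2+\sup_{t_0<\dots<t_k}\sum_i\|w(t_i)-w(t_{i-1})\|^2 .
\]
For $v$ with values in $\cH$ we put $\|v\|_V=\|e^{-t\bA}v\|_{V^2}$. All norms in time are over $[0,T]$, and all constants are independent of $T$. Let
\[
S=S(T)=\|v\|_V+\|\eta\|_{L^2E_-}+\|\rho(z)\|_{L^2}.
\]

\begin{theorem}[Main Estimate]\label{thm:est}
For $\epsilon_0$ small we have $S(T)\lesssim\epsilon$ for all $T>0$.
\end{theorem}

\begin{proof}[Theorem \ref{thm:est} implies Theorem \ref{thm:main}]
A function of finite quadratic variation has a limit at infinity. Hence $v=e^{t\bA}\eta_++o(1)$ in $\cH$, with $\|\eta_+\|_\cH\lesssim\epsilon$. By dispersion $\|\eta\|_-+\|\eta_1\|_{L^4}\to0$. For each $j$, some multiple of $\mathbf e_j$ is in $\Rm$, so a power of $z_j$ is in $L^2$. As $\dot z$ is bounded, $z\to0$. Thus $r\to0$ and $\dot\theta-p\to0$. In setting (I) we are done.

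In setting (II) it remains to see that $p$ converges. The quantities $\Pi_j(\bu)=\int D_ju_1\cdot u_2\,dx$ are conserved, and
\[
\Pi(\bu)=\Pi(\bQ_{p(t)})+\Pi(\eta_+)+o(1).
\]
So it suffices to show that $p\mapsto\Pi(\bQ_p)$ is a local diffeomorphism. Its Jacobian matrix is $\Omega(D_j\bQ,\partial_{p_k}\bQ)$, where $\Omega(g,g')=\int(g_1\cdot g_2'-g_2\cdot g_1')\,dx$. The operator $\cL$ is skew for $\Omega$, so $\Omega$ is nondegenerate on the generalized kernel. Since $\Omega(D_j\bQ,D_k\bQ)=0$, the matrix is invertible.
\end{proof}

By \eqref{lab}, $e^{-t\bA}v$ is Lipschitz in $t$. So $S(T)$ is finite and continuous, and $S(0)\lesssim\epsilon$. By a continuity argument, Theorem \ref{thm:est} follows from the next statement.

\begin{proposition}\label{prop:boot}
If $S\le1$, then $S\lesssim\err:=\epsilon+\epsilon^{1/4}S+S^2$.
\end{proposition}

We assume $S\le1$ in the rest of this section. Let $U(t,s)=e^{-(\theta(t)-\theta(s))\cdot D}e^{(t-s)\bA}$ be the free propagator in the moving frame. The following estimates are proved in Section \ref{sec:free}.

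\begin{proposition}\label{prop:free}
Let $\theta$ be any $C^1$ path with $|\dot\theta-p_0|\le\kappa\le1/2$. Then, for arbitrary $h$ and $v$, we have $\|v_1\|_{L^4_{t,x}}\lesssim\|v\|_V$ and
\begin{gather}
\Big\|\int_0^te^{(t-s)\bA}e^{\theta(s)\cdot D}h(s)\,ds\Big\|_V\lesssim\|h\|_{L^2E_+},\label{f1}\\
\|U(t,s)-e^{(t-s)\cL_0}\|_{E_+\to E_-}\lesssim\jp{t-s}^{-3/2}\min(1,\kappa|t-s|).\label{f2}
\end{gather}
If $v^0=e^{t\bA}g+\int_0^te^{(t-s)\bA}\mathbf f(v(s))\,ds$, then
\begin{equation}\label{f3}
\|v^0\|_V+\|e^{-\theta\cdot D}v^0\|_{L^2E_-}\lesssim\|g\|_\cH+\|v\|_V^2+\|v\|_V^3 .
\end{equation}
\end{proposition}

We apply this with $\kappa\lesssim\epsilon$. The right side of \eqref{f2} then has integral $O(\epsilon^{1/2})$ in $t-s$. Also $\|\beta\|_{L^2}\lesssim\epsilon S+S^2$, and so \eqref{hexp} gives
\begin{equation}\label{hsize}
\|h\|_{L^2E_+}\lesssim\err+\|\eta\|_{L^2E_-}+\|\rho\|_{L^2}\lesssim\epsilon+S .
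\end{equation}
Define the retarded operators
\[
\mathcal Th=\int_0^tU(t,s)h(s)\,ds,\quad \mathcal T_0h=\int_0^te^{(t-s)\cL_0}h(s)\,ds,\quad \widetilde{\mathcal T}h=\int_0^te^{(t-s)\widetilde\cL}h(s)\,ds .
\]
We have $(\zeta-\widetilde\cL)^{-1}=(\zeta-\cL)^{-1}(1-P)+(\zeta+1)^{-1}P$. Thus Assumption \ref{ass:lap} and the Paley--Wiener theorem show that $\widetilde{\mathcal T}:L^2E_+\to L^2E_-$ is bounded. Take $g=v(0)$ in \eqref{f3} and put $\eta^0=e^{-\theta\cdot D}v^0$. Duhamel's formula for \eqref{lab} becomes
\begin{equation}\label{duh}
\eta=\eta^0+\mathcal Th .
\end{equation}

\begin{lemma}\label{lem:loc}
We have $S\lesssim\err+\|\rho\|_{L^2}$ and
\begin{equation}\label{hmain}
\Big\|h-(1+\widetilde\cV\widetilde{\mathcal T})\,2\Re\sum_{\bn\in\Rm}z^\bn G_\bn\Big\|_{L^2E_+}\lesssim\err .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=\eta^0+(\mathcal T-\mathcal T_0)h$. By \eqref{f2}, \eqref{f3} and \eqref{hsize}, $\|\psi\|_{L^2E_-}\lesssim\err$. By \eqref{duh}, $\eta-\psi=\mathcal T_0h$. Put $k=h-\widetilde\cV(\eta-\psi)$. Then $\eta-\psi=\mathcal T_0(\widetilde\cV(\eta-\psi)+k)$, which means
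\[
\eta=\psi+\widetilde{\mathcal T}k,\qquad h=(1+\widetilde\cV\widetilde{\mathcal T})k .
\]
By \eqref{hexp}, $k=2\Re\sum z^\bn G_\bn+O(\err)$ in $L^2E_+$. This gives \eqref{hmain} and $\|\eta\|_{L^2E_-}\lesssim\err+\|\rho\|_{L^2}$. The same bound for $\|v\|_V$ follows from \eqref{duh}, \eqref{f1}, \eqref{f3} and the first inequality in \eqref{hsize}.
\end{proof}

No bound for $\mathcal T_0:L^2E_+\to L^2E_-$ was used here. This matters because that bound is false in dimension two.

We turn to $\rho$. For a function $a$ on $[0,T]$ we write $\mathcal Fa(\tau)=\int_0^Te^{\im\tau t}a(t)\,dt$.

\begin{lemma}\label{lem:out}
We have $\int_\R\gamma_\tau(\mathcal Fh(\tau))\,d\tau\lesssim\err^2$.
\end{lemma}

\begin{proof}
Let $(g,g')_*=(B^{-1}g,B^{-1}g')_\cH$. Then $|(g,g')_*|\lesssim\|g\|_-\|g'\|_+$, and both $U(t,s)$ and $e^{t\cL_0}$ are unitary for this product. By \eqref{duh}, Lemma \ref{lem:mod} and \eqref{f3},
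\[
\int_0^T\!\!\int_0^T(U(t,s)h(s),h(t))_*\,ds\,dt=\|\mathcal Th(T)\|_*^2=\|\eta(T)-\eta^0(T)\|_*^2\lesssim(\epsilon+S^2)^2 .
\]
By \eqref{f2} and \eqref{hsize}, replacing $U(t,s)$ by $e^{(t-s)\cL_0}$ changes the left side by $O(\epsilon^{1/2}(\epsilon+S)^2)=O(\err^2)$. After this replacement the left side is $\|\int_0^Te^{-s\cL_0}h(s)\,ds\|_*^2$. By \eqref{gamma}, this is the integral in the statement.
\end{proof}

\begin{lemma}\label{lem:freq}
Let $a_\bn=1_{[0,T]}z^\bn$. For $\delta>0$ and $\bn\in\Rm$ we have
\[
\|\mathcal Fa_\bn\|_{L^2(|\tau-\Lambda_\bn|>\delta)}\le C_\delta\,\err .
\]
\end{lemma}

\begin{proof}
By \eqref{zn} and Lemma \ref{lem:h}, $\frac d{dt}z^\bn=-\im\Lambda_\bn z^\bn+\sum c_{\bn\bn'}z^{\bn'}+O(\beta)$. Integration by parts gives
\[
\im(\tau-\Lambda_\bn)\mathcal Fa_\bn=\big[e^{\im\tau t}z^\bn\big]_0^T-\sum_{\bn'}c_{\bn\bn'}\mathcal Fa_{\bn'}+O_{L^2}(\err).
\]
The boundary term is $O(\epsilon)$ uniformly in $\tau$, and $(\tau-\Lambda_\bn)^{-1}$ is bounded and square integrable on $|\tau-\Lambda_\bn|>\delta$. Since $\Lambda_{\bn'}=\Lambda_\bn$ and $|\bn'|>|\bn|$, we conclude by downward induction on $|\bn|$.
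\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:boot}]
We write $o_\delta(1)$ for numbers which depend only on $\delta$ and tend to $0$ with $\delta$. The operator $1+\widetilde\cV\widetilde{\mathcal T}$ is real, and it is a Fourier multiplier in time with the bounded symbol $1+\widetilde\cV(-\im\tau+0-\widetilde\cL)^{-1}$. This symbol is continuous at $\tau=\Lambda_\bn$, where it maps $G_\bn$ to $\widetilde G_\bn$, because $PG_\bn=0$. Hence \eqref{hmain} and Lemma \ref{lem:freq} give
\begin{equation}\label{hfinal}
\Big\|h-2\Re\sum_{\bn\in\Rm}a_\bn\widetilde G_\bn\Big\|_{L^2E_+}\le C_\delta\err+o_\delta(1)S .
\end{equation}
Take $\delta$ so small that the intervals $I_\Lambda=[\Lambda-\delta,\Lambda+\delta]$ are disjoint, lie in $(\mu,\infty)$ and contain no threshold. Let $A_\Lambda=\sum_{\Lambda_\bn=\Lambda}a_\bn\widetilde G_\bn$. By \eqref{hfinal} and Lemma \ref{lem:freq},
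\[
\|1_{I_\Lambda}\mathcal Fh-\mathcal FA_\Lambda\|_{L^2(\R;E_+)}\le C_\delta\err+o_\delta(1)S .
\]
On $I_\Lambda$ we have $\gamma_\tau=\gamma_\Lambda+o_\delta(1)$ as forms on $E_+$. By Plancherel's theorem and Lemma \ref{lem:out},
\[
2\pi\int_0^T\gamma_\Lambda(A_\Lambda(t))\,dt=\int_\R\gamma_\Lambda(\mathcal FA_\Lambda(\tau))\,d\tau\le C_\delta\err^2+o_\delta(1)S^2 .
\]
We sum over $\Lambda$ and use Assumption \ref{ass:fgr}. This gives $\|\rho\|_{L^2}\le C_\delta\err+o_\delta(1)S$. By Lemma \ref{lem:loc}, $S\le C_\delta\err+o_\delta(1)S$, and it remains to fix $\delta$ small.
\end{proof}

\section{Construction of the refined profile}\label{sec:rp}

Let $\Sigma^k=\{g:\jp x^{2\sigma}g\in H^{k+1}\times H^k\}$ and $\cL_p=\bA-p\cdot D+\bF'(\bQ_p)$. The operator $\cL_p:\Sigma^3\to\Sigma^2$ is smooth in $p$ and equals $\cL$ at $p_0$. By the remarks which open Section \ref{sec:mod}, the resolvent of $\cL$ maps $\Sigma^2$ to $\Sigma^3$. So does the reduced resolvent at each isolated eigenvalue.

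\begin{proof}[Proof of Proposition \ref{prop:rp}]
We look for $X$ such that $X_\theta-p$ and $X_p$ are combinations of the monomials $z^\bm$, $\bm\in\mathbf M$, with $\lambda(\bm)=0$, and $X_{z_j}$ is a combination of those with $\lambda(\bm)=\lambda_j$. The coefficients depend on $p$. For $\bm\in\mathbf M$ we require that the coefficient of $z^\bm$ in the Taylor expansion of \eqref{residual} be $0$ if $\bm$ is not resonant, and be an element $G_\bm(p)$ of $\ker P$ if $\bm$ is resonant. The coefficient of degree zero vanishes, since $e^{tp\cdot D}\bQ_p$ is a solution. We proceed by induction on the degree.

In degree one, let $\Phi_j(p)$ be the image of $\Phi_j$ under the Riesz projection of $\cL_p$ for a small circle around $-\im\lambda_j$. The vectors $\Phi_i(p)$ with $\lambda_i=\lambda_j$ are a basis of an invariant subspace of $\cL_p$. We take $2\Re\sum z_j\Phi_j(p)$ as the linear part of $\Phi$, and the matrix of $\cL_p$ in these bases as the linear part of $X_z$. At $p_0$ this matrix is $\operatorname{diag}(-\im\lambda_j)$.

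Let $k\ge2$, and suppose that the terms of degree less than $k$ are known and smooth in $p$. To each $\bm\in\mathbf M$ of degree $k$ we attach an unknown pair $(\Phi_\bm,Y_\bm)\in\Sigma^3\times\Sigma^2$, as follows.
\begin{itemize}
\item If $\bm$ is not resonant, then $|\lambda(\bm)|<\mu$ by Lemma \ref{lem:comb}. Let $P_\bm$ be the Riesz projection of $\cL$ at $-\im\lambda(\bm)$, which may be zero. We take $\Phi_\bm\in\ker P_\bm$ and $Y_\bm$ in the range of $P_\bm$. The coordinates of $Y_\bm$ along $D_j\bQ$, $\partial_{p_j}\bQ$, $\Phi_j$, $\overline\Phi_j$ are the coefficients of $z^\bm$ in $X_{\theta_j}$, $X_{p_j}$, $X_{z_j}$, $\overline{X_{z_j}}$ respectively.
\item If $\bm$ is resonant, we take $\Phi_\bm$ in the range of $P$ and $Y_\bm=G_\bm\in\ker P$.
\end{itemize}
The requirements in degree $k$ form a linear system for these unknowns, smooth in $p$. At $p=p_0$ it decouples into
\begin{equation}\label{hom}
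(\cL+\im\lambda(\bm))\Phi_\bm-Y_\bm=\text{terms determined in lower degree}.
\end{equation}
In both cases the left side of \eqref{hom} is an isomorphism onto $\Sigma^2$. So the system has a unique solution for $p$ near $p_0$, and the solution is smooth in $p$. By uniqueness, exchanging $\bm_+$ and $\bm_-$ conjugates it. Therefore $\Phi$, $X_\theta$ and $X_p$ are real, and the coefficients assigned to $X_{z_j}$ and $\overline{X_{z_j}}$ are consistent. The induction ends because $\mathbf M$ is finite.

Set $G_\bn=G_{(\bn,0)}(p_0)$. By Lemma \ref{lem:comb}, the monomials outside $\mathbf M$ contribute $O(|z|\rho)$ to $\cR$ in $E_+$. So does a Taylor remainder of sufficiently high order, because $\Rm$ contains a multiple of each $\mathbf e_j$. This proves \eqref{Rexp}.

Finally, every monomial $z^\bm$ in $d_z(z^\bn)X_z$ has $\lambda(\bm)=\Lambda_\bn>\mu$. By Lemma \ref{lem:comb}, either it is $O(|z|\rho)$, or it equals $z^{\bn'}$ with $\bn'\in\Rm$ and $\Lambda_{\bn'}=\Lambda_\bn$. At $p=p_0$ the part of lowest degree is $-\im\Lambda_\bn z^\bn$. This proves \eqref{zn}.
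\end{proof}

\section{A trilinear estimate and proof of Proposition \ref{prop:free}}\label{sec:free}

We use two facts about a function $w\in V^2(\R)$ with $w(-\infty)=0$, see \cite[Section 2]{HHK}.
\begin{itemize}
\item[(V1)] For $q>2$ one can write $w=\sum_kc_kw_k$ with $\sum|c_k|\lesssim_q\|w\|_{V^2}$, where each $w_k$ is a step function $\sum_i1_{[t_{i-1},t_i)}g_i$ with $\sum_i\|g_i\|^q=1$.
\item[(V2)] $\|w(\cdot+s)-w\|_{L^2_t}\le|s|^{1/2}\|w\|_{V^2}$ for all $s\in\R$.
\end{itemize}
Let $\Delta_L$, $L=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections, and let $B_a=\sqrt{m_a^2-\Delta}$. For $d=2,3$ we have the Strichartz estimates \cite{St,IMN}
\[
\|e^{\pm\im tB_a}\Delta_Lg\|_{L^4_{t,x}}\lesssim L^{1/2}\|\Delta_Lg\|_{L^2},\qquad \|e^{\pm\im tB_a}g\|_{L^3_tL^6_x}\lesssim\|g\|_{H^1}.
\]
By Minkowski's inequality and (V1) they imply
\begin{equation}\label{str}
\|e^{\pm\im tB_a}w\|_{L^4_tB^{s-1/2}_{4,2}}\lesssim\|w\|_{V^2H^s},\qquad \|e^{\pm\im tB_a}w\|_{L^3_tL^6_x}\lesssim\|w\|_{V^2H^1}.
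\end{equation}

\begin{lemma}\label{lem:tri}
Let $m_1,m_2,m_3>0$ satisfy the three strict triangle inequalities, let $\iota_j\in\{\pm1\}$, and let $(s_1,s_2,s_3)=(1,1,0)$. If the functions $u_j=e^{\iota_j\im tB_j}w_j$ have compact support in time, then
\[
\Big|\iint u_1u_2u_3\,dx\,dt\Big|\lesssim\prod_{j=1}^3\|w_j\|_{V^2H^{s_j}} .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{nonres}
\Big|\sum_j\iota_j\jp{\xi_j}_j\Big|\gtrsim\big(\min_j\jp{\xi_j}\big)^{-1}\qquad\text{if }\xi_1+\xi_2+\xi_3=0 .
\end{equation}
Up to relabeling, only $\jp{\xi_1}_1+\jp{\xi_2}_2-\jp{\xi_3}_3$ with $|\xi_1|\ge|\xi_2|$ needs an argument. The number $q=\jp{\xi_1}_1\jp{\xi_2}_2-\xi_1\cdot\xi_2$ satisfies $q\ge m_1m_2$ and $q\ge\jp{\xi_1}_1(\jp{\xi_2}_2-|\xi_2|)\gtrsim\jp{\xi_1}/\jp{\xi_2}$. Since $m_3<m_1+m_2$,
\[
\jp{\xi_1}_1+\jp{\xi_2}_2-\jp{\xi_3}_3=\frac{m_1^2+m_2^2-m_3^2+2q}{\jp{\xi_1}_1+\jp{\xi_2}_2+\jp{\xi_3}_3}\gtrsim\frac q{\jp{\xi_1}}\gtrsim\frac1{\jp{\xi_2}} .
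\]
This is \eqref{nonres} unless $\jp{\xi_3}\ll\jp{\xi_2}$, and in that case the left side is at least $1$.

Normalize the three norms to be $1$, and decompose each $u_j$ dyadically. Group the terms according to the lowest of the three frequencies, $L_0$, and the first index $i$ which carries it. The other two frequencies are then comparable to a single $L\ge L_0$. It suffices to bound each group by $CL_0^{-1/2}$.

Let $w_j^{\rm lo}$ be a smooth truncation of $w_j$ to time frequencies at most $c/L_0$. Let $w_j^{\rm hi}=w_j-w_j^{\rm lo}$, and define $u_j^{\rm lo}$ and $u_j^{\rm hi}$ accordingly. The truncation is a convolution with a kernel bounded in $L^1_t$, so it is bounded on $V^2$. Thus \eqref{str} holds for $u_j$ and $u_j^{\rm lo}$. Together with (V2), this gives
\[
\|\Delta_Lu_j\|_{L^4_{t,x}}+\|\Delta_Lu_j^{\rm lo}\|_{L^4_{t,x}}\lesssim L^{1/2-s_j},\qquad \|\Delta_Lu_j^{\rm hi}\|_{L^2_{t,x}}\lesssim L_0^{1/2}L^{-s_j}.
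\]
If $c$ is small, the product $u_1^{\rm lo}u_2^{\rm lo}u_3^{\rm lo}$ contributes nothing to the group, by \eqref{nonres}. What is left is
\[
u_1^{\rm hi}u_2u_3+u_1^{\rm lo}u_2^{\rm hi}u_3+u_1^{\rm lo}u_2^{\rm lo}u_3^{\rm hi}.
\]
We put the factor $u_j^{\rm hi}$ in $L^2_{t,x}$ and the other two in $L^4_{t,x}$.

If $j=i\in\{1,2\}$, the first factor gives $L_0^{-1/2}$. The other two are bounded in $L^4_tB^{1/2}_{4,2}$ and $L^4_tB^{-1/2}_{4,2}$, so the sum over $L$ is bounded by the Cauchy--Schwarz inequality. In the other cases, the term of frequency $L$ is bounded by a constant times
\[
L^{-1/2}\ \ (i\le2,\ j\ne i),\qquad L_0^{1/2}L^{-1}\ \ (i=j=3),\qquad L_0L^{-3/2}\ \ (i=3,\ j\le2).
\]
Each of these sums over $L\ge L_0$ to $O(L_0^{-1/2})$.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $d=3$, and let the translation part of $\alpha$ have length at most $|t|/2$. Then
\[
\|\jp x^{-\sigma}e^{\alpha\cdot D}e^{t\bA}g\|_\cH\lesssim\jp t^{-3/2}\|g\|_+ .
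\]
\end{lemma}

\begin{proof}
Let $|t|\ge1$. Inside the light cone, the kernel of $e^{t\bA}$ consists of constant multiples of $J_1(m_a\sqrt{t^2-|x|^2})/\sqrt{t^2-|x|^2}$ and of its time derivatives, where $J_1$ is the Bessel function. For $|x|\le3|t|/4$ these functions and all their derivatives are $O(|t|^{-3/2})$. Cut off both $g$ and the result smoothly to $|x|\le|t|/8$. For the inner pieces, the kernel bound and $\sigma>3/2$ give the estimate. If one of the pieces is outer, the weight and unitarity give $O(|t|^{-\sigma})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
The bound in $L^4_{t,x}$ is contained in \eqref{str}.

In setting (I) the left side of \eqref{f2} is zero. In setting (II) we have $U(t,s)=e^{-\alpha\cdot D}e^{(t-s)\cL_0}$, where $\alpha=\int_s^t(\dot\theta-p_0)$ and $|\alpha|\le\kappa|t-s|$. Lemma \ref{lem:decay} bounds each of the two operators in \eqref{f2} by $C\jp{t-s}^{-3/2}$. It also bounds their difference by $C|\alpha|\jp{t-s}^{-3/2}$, because
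\[
e^{-\alpha\cdot D}-1=-\int_0^1(\alpha\cdot D)e^{-y\alpha\cdot D}\,dy,\qquad \|D_jg\|_-\lesssim\|\jp x^{-\sigma}g\|_\cH .
\]
This proves \eqref{f2}.

Next we claim that, for every interval $I$,
\begin{equation}\label{int}
\Big\|\int_Ie^{-s\bA}e^{\theta(s)\cdot D}h(s)\,ds\Big\|_\cH^2\lesssim\int_I\|h(s)\|_+^2\,ds .
\end{equation}
For $d=3$ we expand the square. By Lemma \ref{lem:decay}, $|(U(t,s)h(s),h(t))_\cH|\lesssim\jp{t-s}^{-3/2}\|h(s)\|_+\|h(t)\|_+$, and Young's inequality applies. For $d=2$ there is no $\theta$. Polar coordinates and Plancherel's theorem in time reduce \eqref{int} to
\[
\sup_{k>0}\frac{\jp k}k\int_{|\xi|=k}|\widehat g|^2\,dS\lesssim\|\jp x^\sigma g\|_{L^2}^2 .
\]
For $k\ge1$ this is the trace theorem. For $k\le1$ it holds because $\widehat g$ is bounded and the circle has length $2\pi k$. Summing \eqref{int} over the intervals of a partition gives \eqref{f1}. It gives the same bound for the integral over $[t,T]$.

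It remains to prove \eqref{f3}. For all $v$ and $w$ on $[0,T)$ we have
\begin{equation}\label{dual}
\Big|\int_0^T(\mathbf f(v),w)_\cH\,dt\Big|=\Big|\iint f(v_1)\cdot w_2\,dx\,dt\Big|\lesssim\big(\|v\|_V^2+\|v\|_V^3\big)\|w\|_V .
\end{equation}
Indeed, extend $v$ and $w$ by zero. Each component of $v_1$ is a sum of two functions of the form $e^{\pm\im tB_a}\widetilde v$ with $\|\widetilde v\|_{V^2H^1}\lesssim\|v\|_V$. The same holds for $w_2$, with $L^2$ in place of $H^1$. Since $f$ is a gradient, $\partial_a\partial_bf_c(0)$ is symmetric in $a,b,c$. So by Assumption \ref{ass:mass}, Lemma \ref{lem:tri} applies to every term of the quadratic part of $f$. The rest of $f$ is $O(|v_1|^3)$, which is bounded in $L^1_tL^2_x$ by \eqref{str}. This proves \eqref{dual}.

We use \eqref{dual} with two choices of $w$. First take $w=\sum_i1_{[t_{i-1},t_i)}e^{t\bA}g_i$ with $\sum\|g_i\|_\cH^2\le1$. Then $\|w\|_V\lesssim1$, and the supremum over the $g_i$ and over the partitions gives the bound for $\|v^0\|_V$. Next, for $\|k\|_{L^2E_+}\le1$, take
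\[
w(s)=\int_s^Te^{(s-t)\bA}e^{\theta(t)\cdot D}k(t)\,dt .
\]
Then $\|w\|_V\lesssim1$ by \eqref{int}, and
\[
\int_0^T(e^{-\theta\cdot D}v^0,k)_\cH\,dt=(g,w(0))_\cH+\int_0^T(\mathbf f(v),w)_\cH\,ds .
\]
Since $B^{-2}$ preserves polynomial weights, $\|y\|_-\lesssim\sup_{\|k\|_+\le1}|(y,k)_\cH|$ for $y\in\cH$. Hence the supremum over $k$ gives the bound for $\|e^{-\theta\cdot D}v^0\|_{L^2E_-}$.
\end{proof}

\appendix

\section{Proofs of Lemma \ref{lem:comb} and Proposition \ref{prop:gen}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:comb}]
By minimality, $\Lambda_\bn\le\mu+\max_j\lambda_j$ for $\bn\in\Rm$. So both sets are finite. If $\bm\in\mathbf M$ is not resonant, then $\Lambda_{\bm_+}$ and $\Lambda_{\bm_-}$ are at most $\mu$. They are less than $\mu$ by Assumption \ref{ass:disc}, since $\mu$ is a threshold. Hence $|\lambda(\bm)|<\mu$. If $\bm\notin\mathbf M\cup\{0\}$, then $\bm_++\bm_-$ is strictly larger than some $\bn\in\Rm$, and so $|z^\bm|\le|z||z^\bn|$.
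\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gen}]
Fix $\bn\in\Rm$. Let $e\not\equiv0$ be the real or the imaginary part of a distorted plane wave with $He=\Lambda_\bn^2e$. Since $g_\bn$ is real, it suffices to obtain $\int g_\bn e\,dx\ne0$. This integral is a continuous polynomial in $b$, of degree at most $|\bn|-1$. Its homogeneous part of that degree is $\int g_\bn^0e\,dx$, where $g^0_\bn$ and $\phi^0_\bn$ are given by the recursion of Remark \ref{rem:fgr} with $f=0$. The complement of the zero set of a nonzero continuous polynomial is open and dense, and $\Rm$ is finite. So we only need one $b$ with $\int g_\bn^0e\,dx\neq0$.

By unique continuation there is a point $x_0$ at which $e$ and all the $\phi_j$ are nonzero. After changing signs we may assume that they are positive near $x_0$. For $\Lambda_{\bn'}<m$ and $|\bn'|\ge2$, the resolvent identity shows that the kernels of $(H-\Lambda_{\bn'}^2)^{-1}$ and $(-\Delta+m^2-\Lambda_{\bn'}^2)^{-1}$ differ by a bounded function. Indeed, for $d\le3$ both operators map $L^1$ to $L^2$ and $L^2$ to $L^\infty$. The second kernel tends to $+\infty$ at the diagonal. Hence there is a small ball $\mathcal B$ around $x_0$ such that all the kernels in the recursion are positive on $\mathcal B\times\mathcal B$.

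Take $b\ge0$, $b\not\equiv0$, supported in $\mathcal B$. By induction, each $\phi^0_{\bn'}$ is positive on $\mathcal B$, and each $g^0_{\bn'}$ is $b$ times a function which is positive on $\mathcal B$. Therefore $\int g_\bn^0e\,dx>0$.
\end{proof}

\end{document}
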